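\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mob}{M\ddot{o}b}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
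\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\ba}{\mathbf a}
\newcommand{\bg}{\mathbf g}

\title{Haag-Kastler nets for non-unitary vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct local nets of bounded operators from vertex operator algebras which need not be unitary. Every self-dual $C_2$-cofinite vertex operator algebra of CFT type, whether rational or logarithmic, has a Hilbert space completion carrying a M\"obius-covariant net of weakly closed algebras. The net is Haag dual, has the Bisognano-Wichmann property, and determines the vertex algebra. In the presence of an invariant Hermitian form the completion is a Krein space and the local algebras are $*$-algebras. The construction also covers the Virasoro algebra at every complex central charge and the principal $W$-algebras. Positivity is replaced by a bound on correlation functions which is exponential in the number of insertions, and which we derive from $C_2$-cofiniteness by a blow-up argument.
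\end{abstract}

\tableofcontents

\section{Introduction}

Chiral conformal field theory can be formulated with vertex operator algebras (VOAs), or with Haag-Kastler nets of bounded operators on the circle \cite{BGL93,GF93}. For unitary theories the passage from the first formulation to the second was set up in \cite{CKLW18}, and in geometric form in \cite{Ten19a,Ten19b,HT26}. Wang and Yang \cite{WY26} have recently shown that every simple unitary VOA generates a conformal net (see also \cite{OAI26} for the strongly rational case). All of these arguments depend on a positive definite invariant form, and so they leave out the Yang-Lee model, the other non-unitary minimal models, and the logarithmic theories.

Tener \cite{Ten25} asked whether the operator algebraic approach can be extended to non-unitary theories. Using the Wightman fields of \cite{CRTT25}, he proved versions of the Bisognano-Wichmann property and of Haag duality for algebras of unbounded smeared fields on a locally convex space. In this article we construct nets of \emph{bounded} operators for a large class of non-unitary VOAs, and prove that they have both properties.

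Without positivity there is no given norm, and no spectral theorem with which to make bounded operators out of fields. There is also a quantitative constraint: the vacuum expectation of a word in finitely many bounded operators grows at most exponentially with its length. We therefore begin with an estimate that is uniform in the number of fields. For distinct points $z_1,\dots,z_n\in\bbC$ put
\[
r_i=\min_{j\ne i}|z_i-z_j|.
\]
We call a vertex algebra $\cV$ of CFT type \textbf{stable} if one can assign a constant $K(a)$ to each homogeneous $a\in\cV$ so that
\begin{equation}\label{eq:stable}
|\ip{a_1(z_1)\cdots a_n(z_n)}|\le\prod_{i=1}^nK(a_i)\,r_i^{-\wt a_i}
\end{equation}
for all $n$, all homogeneous $a_i$, and all distinct $z_i$.

\begin{thmalpha}\label{thm:A}
Every $C_2$-cofinite vertex algebra of CFT type is stable, and so is every graded subquotient of such a vertex algebra.
\end{thmalpha}

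We now describe the net. A VOA is \textbf{self-dual} if it has a nondegenerate invariant bilinear form $(\,\cdot\,,\,\cdot\,)$. We write $x^\top$ for the transpose with respect to this form, and $\varphi_a(f)$ for the field of a quasiprimary vector $a$ smeared with $f\in C^\infty(S^1)$. If $\cH$ is a completion of $\cV$, then $\cH^\infty$ denotes the smooth vectors for $L_0$. For an interval $I\subset S^1$, with complementary open interval $I'$, we put
\begin{equation}\label{eq:net}
\cA(I)=\left\{x\in B(\cH):\ \begin{array}{l}(\varphi_a(f)^\top\eta,x\xi)=(\eta,x\varphi_a(f)\xi)\text{ for all }\xi,\eta\in\cH^\infty,\\ \text{all quasiprimary $a$, and all $f$ with }\supp f\subset I'\end{array}\right\}.
\end{equation}
Finally, $I_\pm$ are the upper and lower semicircles, and $V_t=e^{t(L_1-L_{-1})/2}$ implements the M\"obius flow which preserves them.

\begin{thmalpha}\label{thm:B}
Let $\cV$ be a stable self-dual VOA of CFT type. Then $\cV$ has a Hilbert space completion $\cH$, with mutually orthogonal weight spaces, for which the following hold.
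\begin{enumerate}[(i)]
\item The bilinear form identifies $\cH$ isometrically with its dual. The fields satisfy polynomial energy bounds, and $L_{-1},L_0,L_1$ integrate to a strongly continuous representation $U$ of $\Mob$ by bounded operators.
\item The $\cA(I)$ form an isotonous, M\"obius-covariant, irreducible net of weakly closed unital algebras. The vacuum $\Omega$ is cyclic and separating for each $\cA(I)$. Every field smeared in $I$ is a limit of elements of $\cA(I)$, as a bilinear form on $\cH^\infty$.
\item \textup{(Haag duality)} $\cA(I)'=\cA(I')$, where the commutant is taken in $B(\cH)$.
\item \textup{(Bisognano-Wichmann property)} If $x\in\cA(I_\pm)$, then $t\mapsto V_tx\Omega$ extends to a continuous $\cH$-valued function on the strip $0\le\pm\Im\tau\le\pi$, holomorphic in the interior, whose value at $\pm i\pi$ is $x^\top\Omega$.
\item The data $(\cH,\cA,U,\Omega)$ determine the vertex algebra $\cV$.
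\end{enumerate}
Suppose in addition that $\cV$ is involutive, with PCT operator $\theta$. Then $\cH$ can be chosen to be a Krein space for the invariant Hermitian form, with $\theta$ isometric. Each $\cA(I)$ is then closed under the Krein adjoint, $x^\top\Omega=\theta x^*\Omega$, and $\theta\cA(I_+)\theta=\cA(I_+)'$.
\end{thmalpha}

\begin{coralpha}\label{cor:C}
Theorem~\ref{thm:B} applies to every self-dual $C_2$-cofinite VOA of CFT type, and in particular to all Virasoro minimal models and all triplet algebras. It also applies to the simple Virasoro VOA at every $c\in\bbC$, and to the simple principal $W$-algebra of any simple Lie algebra at any non-critical level.
\end{coralpha}

Stability is a real restriction. We show in Proposition~\ref{prop:affine} that a simple affine vertex algebra is stable exactly when its level is a non-negative integer.

The proof of Theorem~\ref{thm:B} has four steps. Stability provides a norm on $\cV$, given by a supremum of correlation functions. Quasiconformal deformations and Nehari's bound on the Schwarzian derivative show that the stress tensor can be exponentiated in this norm (Section~\ref{sec:banach}). Inserting a field into a partially thin annulus then gives bounded local operators (Section~\ref{sec:local}). We replace the norm by a self-dual Hilbert norm (Section~\ref{sec:hilbert}), and finally deduce duality from the Bisognano-Wichmann theorem of \cite{Ten25} (Section~\ref{sec:duality}).

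Several of these ideas have precursors. Completions of vertex algebras defined by correlation functions go back to Huang \cite{Hua99}. Insertions in partially thin annuli are an idea of Henriques, developed for unitary theories in \cite{Ten19a,Ten19b}, and their boundedness is the integrability condition of \cite{HT26}. For unitary VOAs, \cite{WY26} obtains bounds which are exponential in the number of insertions by using positivity, and also controls the conformal anomaly through the Schwarzian. Hilbert and Krein structures for indefinite Wightman theories were introduced in \cite{MS80}, and weak commutants of fields as in \eqref{eq:net} were studied in \cite{DSW86}.

Three points are left open. For non-unitary $\cV$ our Hilbert norm depends on choices, and we make no uniqueness claim. All smooth real vector fields are integrated on an auxiliary Banach space, but on $\cH$ we prove only M\"obius covariance. We also do not treat representations other than the vacuum.

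\section{Background}\label{sec:background}

\subsection{Vertex algebras and correlation functions}

All vertex algebras are complex and of CFT type: $\cV=\bigoplus_{n\ge0}\cV(n)$ with $\cV(0)=\bbC\Omega$ and $\dim\cV(n)<\infty$. We write $P_n$ for the projection onto $\cV(n)$, and put $\cV_{\le d}=\bigoplus_{n\le d}\cV(n)$ and $\widehat\cV=\prod_n\cV(n)$. For $a\in\cV(d)$ we write
\[
Y(a,z)=\sum_ma_{(m)}z^{-m-1}=\sum_na_nz^{-n-d}.
\]
The correlation function $\ip{a_1(z_1)\cdots a_n(z_n)}$ is the rational function given by the coefficient of $\Omega$ in $Y(a_1,z_1)\cdots Y(a_n,z_n)\Omega$ \cite{FHL93}. It is symmetric, translation invariant, and homogeneous of degree $-\sum\wt a_i$. As a function of $z_1$ it vanishes at infinity if $\wt a_1>0$, and its Laurent coefficient of $(z_1-z_i)^{-m-1}$ is obtained by deleting $a_1$ and replacing $a_i$ with $a_{1(m)}a_i$. When $n=1$ we read $r_1=\infty$ and $\infty^0=1$ in \eqref{eq:stable}.

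The vertex algebra is $C_2$-cofinite if $C_2(\cV)=\operatorname{span}\{u_{(-2)}v\}$ has finite codimension. In that case any homogeneous vectors which span $\cV$ modulo $C_2(\cV)$ strongly generate $\cV$ \cite{GN03}.

Now let $\cV$ be a self-dual VOA with conformal vector $\nu$ and central charge $c\in\bbC$. By \cite{Li94}, self-duality means that $\cV$ is simple and $L_1\cV(1)=0$. The form is symmetric, we normalize it by $(\Omega,\Omega)=1$, and distinct weight spaces are orthogonal for it. The space $\cV$ is spanned by the vectors $L_{-1}^ka$ with $a$ quasiprimary, and for quasiprimary $a\in\cV(d)$ we have $a_n^\top=(-1)^da_{-n}$. We call $\cV$ \textbf{involutive} if it is equipped with an antilinear VOA involution $\theta$. The invariant Hermitian form is then $\ip{u,v}=(u,\theta v)$.

We recall the standard rules for changes of coordinate \cite{Hua97,FBZ04}. Germs of biholomorphic maps $\rho$ fixing $0$ act on $\cV$ by operators $\rho_*$ preserving each $\cV_{\le d}$, and the flow of $z^{n+1}\partial_z$ acts by $e^{tL_n}$ for $n\ge0$. With $\rho_z(\zeta)=\rho(z+\zeta)-\rho(z)$ we have
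\begin{equation}\label{eq:huang}
\rho_*Y(a,z)=Y((\rho_z)_*a,\rho(z))\rho_*,\qquad(\rho_z)_*\nu=\rho'(z)^2\nu+\tfrac c{12}S\rho(z)\Omega,
\end{equation}
where $S\rho$ is the Schwarzian derivative. Given germs of biholomorphic maps $g_i:(\bbC,0)\to\bbP^1$ with distinct finite centres $g_i(0)$, let
\[
\ip{g_1,a_1;\dots;g_n,a_n}
\]
be the correlation function of the vectors $(g_i-g_i(0))_*a_i$ placed at the points $g_i(0)$. It does not change when all $g_i$ are postcomposed with one element of $\operatorname{PSL}_2(\bbC)$, and this defines it when a centre is at infinity. If one germ varies with velocity $\dot g=g'\alpha$, where $\alpha=\sum_{n\ge-1}\alpha_nz^{n+1}$, then the derivative is obtained by applying $L(\alpha)=\sum\alpha_nL_n$ to its label.

We abbreviate a list $g_1,a_1;\dots;g_n,a_n$ to $\bg$. Let $\bbD$ be the open unit disk. If $h$ is univalent on $\bbD$ and omits the centres of $\bg$, then \eqref{eq:huang} gives, for $a\in\cV(d)$,
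\begin{equation}\label{eq:ope}
\ip{h,v;\,h(z+\,\cdot\,),a;\,\bg}=\sum_nz^{-n-d}\ip{h,a_nv;\,\bg},\qquad0<|z|<1.
\end{equation}

\subsection{Smeared fields and the Wightman setting}

For quasiprimary $a\in\cV(d)$ and $f=\sum\hat f(n)z^n\in C^\infty(S^1)$ put $\varphi_a(f)=\sum\hat f(n)a_n$, and let $T(f)=\varphi_\nu(f)$. With $\check f(z)=f(1/z)$ we have $\varphi_a(f)^\top=(-1)^d\varphi_a(\check f)$. More generally, for a smooth function $\ba:S^1\to\cV_{\le d}$ let
\[
Y[\ba]=\frac1{2\pi i}\oint Y(\ba(z),z)\,dz.
\]
This is a finite sum of fields $\varphi_a(f)$ with $\supp f\subset\supp\ba$. Once polynomial energy bounds are known, these operators act on smooth vectors and satisfy the smeared commutator formula. In particular, fields with disjoint supports commute, and with $X(z)=zf(z)$ we have
\begin{equation}\label{eq:comm}
[T(f),Y[\ba]]=Y[D_f\ba],\qquad D_f\ba=-(X\ba)'+\sum_{k\ge0}\frac{X^{(k+1)}}{(k+1)!}L_k\ba.
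\end{equation}
Here derivatives are taken with respect to $z$ along the circle.

The fields $\varphi_a$ form a M\"obius-covariant Wightman CFT in the sense of \cite{CRTT25} on the span $\cD$ of the vectors $\varphi_{a_1}(f_1)\cdots\varphi_{a_k}(f_k)\Omega$. The topology of $\cD$ is the finest locally convex one for which such expressions are continuous in the $f_j$. The group $\Mob=\operatorname{PSU}(1,1)$ fixes $\Omega$ and acts on the test functions of a field of weight $d$ by $\beta_d(\gamma)f=(|\gamma'|^{d-1}f)\circ\gamma^{-1}$. Let $\cP(I)$ be the unital algebra generated by the fields smeared in $I$. We use two results about this theory.

\begin{thm}[{\cite[App.~A]{CRTT25}, \cite[Thm.~A]{Ten25}}]\label{thm:quoted}
The space $\cP(I)\Omega$ is dense in $\cD$ for each interval $I$. If $P\in\cP(I_\pm)$ and $\ell$ is a continuous functional on $\cD$, then $t\mapsto\ell(V_tP\Omega)$ extends to a continuous function on the strip $0\le\pm\Im\tau\le\pi$, holomorphic in the interior, whose value at $t\pm i\pi$ is $\ell(V_tP^\top\Omega)$.
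\end{thm}

\section{Stability of \texorpdfstring{$C_2$}{C2}-cofinite vertex algebras}\label{sec:stable}

In this section $\cV$ is $C_2$-cofinite, and no conformal vector is needed. Fix a finite set $\mathsf S$ of homogeneous strong generators of positive weight, and an integer $N\ge2$ such that $\cV(n)\subset C_2(\cV)$ for $n\ge N$.

A \emph{configuration} is a finite set of distinct points $z_i$ with homogeneous labels $a_i$ of weights $d_i$. Let $M_D\in[1,\infty]$ be the least constant such that
\[
|\ip{a_1(z_1)\cdots a_n(z_n)}|\le M_D\prod r_i^{-d_i}
\]
for all configurations with labels in $\mathsf S$ and $\sum d_i\le D$, including the empty one.

We will often add a point $w$ to a configuration. Doing so lowers at most five of the $r_i$, because two points with $|z_i-w|<r_i$ and $|z_j-w|<r_j$ subtend an angle greater than $\pi/3$ at $w$. Deleting a point does not lower any $r_i$.

\begin{lem}\label{lem:resolve}
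There are constants $C(a)$, equal to $1$ for $a\in\mathsf S$, such that every configuration with $\sum d_i\le D$ satisfies
\begin{equation}\label{eq:resolve}
|\ip{a_1(z_1)\cdots a_n(z_n)}|\le M_D\prod C(a_i)r_i^{-d_i}.
\end{equation}
Moreover, every $M_D$ is finite.
\end{lem}
\begin{proof}
We may assume $n\ge2$. Write each label outside $\mathsf S$ as a linear combination of monomials $b^1_{(-n_1)}\cdots b^k_{(-n_k)}\Omega$ with $b^j\in\mathsf S$ and $n_j\ge1$. Inserting such a monomial at $z_i$ amounts to inserting $b^1(w_1)\cdots b^k(w_k)$ and integrating against $\prod(w_j-z_i)^{-n_j}dw_j/2\pi i$ over the circles $|w_j-z_i|=4^{-j}r_i$. Make all of these replacements at once.

The total weight does not increase. The new points near $z_i$ have nearest neighbour distances at least $4^{-k}r_i$. An old point $z_l$ with label in $\mathsf S$ has nearest neighbour distance at least $\frac34r_l$, and each new point affects at most five of these. Since $d_i=\sum_j(\wt b^j+n_j-1)$, the powers of $r_i$ combine to $r_i^{-d_i}$. This proves \eqref{eq:resolve}.

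For finiteness, take labels in $\mathsf S$ and suppose that $r_1$ is the smallest of the $r_i$. As a function of $z_1$, the correlation function is the sum of its polar parts. By \eqref{eq:resolve}, the term of order $m+1$ at $z_i$ is bounded by
\[
CM_{D-1}|z_1-z_i|^{-m-1}r_i^{-(d_1+d_i-m-1)}\prod_{l\ne1,i}r_l^{-d_l}\le CM_{D-1}\prod_lr_l^{-d_l}.
\]
The number of terms is $O(D)$, and $M_0=1$, so the claim follows by induction.
\end{proof}

The main point is that the loss of a factor $D$ in this induction does not occur. If it did, then near an extremal configuration the correlation function would have negligible poles, and would be nearly constant by Liouville's theorem. We could then merge $N$ points without changing its value, and land in $C_2(\cV)$.

\begin{prop}\label{prop:ratio}
The ratios $M_D/M_{D-1}$ are bounded.
\end{prop}
\begin{proof}
Suppose that $\epsilon:=M_{D-1}/M_D\to0$ along a sequence of values of $D$. For each of them choose a configuration with labels in $\mathsf S$ and total weight at most $D$, such that
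\[
\tfrac12\le\mu\,|\ip{a_1(z_1)\cdots a_n(z_n)}|\le1,\qquad\text{where }\mu=M_D^{-1}\prod r_i^{d_i}.
\]
It has at least two points when $D$ is large. After an affine transformation and a relabelling,
\[
z_1=0,\qquad r_1=\min r_i=1,\qquad1=|z_2|\le|z_3|\le\cdots.
\]
Passing to a subsequence, we find $k_0\in\{2,\dots,N\}$ such that the points $z_1,\dots,z_{k_0}$ stay bounded and their labels are constant, and such that, if $k_0<N$, all remaining points tend to infinity. In particular $r_1,\dots,r_{k_0}$ are bounded. Constants $C$ below do not depend on $D$.

Put $u_1=a_1$ and $u_k=a_{k(-1)}u_{k-1}$, and define
\[
F_k=\mu\Big\langle u_k(0)\prod_{i>k}a_i(z_i)\Big\rangle,\qquad G_k(w)=\mu\Big\langle a_k(w)\,u_{k-1}(0)\prod_{i>k}a_i(z_i)\Big\rangle.
\]
We have $|F_1|\ge\frac12$. Fix $k$ with $2\le k\le k_0$. For $i=1$ and for $i>k$ let $B_i$ be the open disk of radius $r_i/3$ about $z_i$. These disks have disjoint closures. Let $E_k$ be the complement of their union. Then $z_k\in E_k$ and $G_k(z_k)=F_{k-1}$, while the mean of $G_k$ over $\partial B_1$ is $F_k$.

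A point $w\in E_k$ lowers at most five nearest neighbour distances, each to no less than $r_i/3$. Hence \eqref{eq:resolve} gives
\begin{equation}\label{eq:Gbound}
|G_k(w)|\le C\operatorname{dist}\big(w,\{0\}\cup\{z_i:i>k\}\big)^{-d_k}\le C,\qquad w\in E_k.
\end{equation}
The coefficients of the polar part $Q_i$ of $G_k$ at $z_i$ are correlation functions of total weight at most $D-1$. By \eqref{eq:resolve}, the coefficient of $(w-z_i)^{-m-1}$ is at most $C\epsilon r_i^{m+1-d_k}$. As $r_i\ge1$, it follows that $|Q_i|\le C\epsilon$ outside $B_i$.

For $R\ge2$ consider $G_k-\sum_{|z_i|<2R}Q_i$. The sum has $O(R^2)$ terms, so this function is bounded by $C(1+R^2\epsilon)$ on $E_k$. If $B_i$ meets $\{|w|\le R\}$, then $|z_i|<2R$, because $r_i\le|z_i|$ for $i\ne1$. The function is then holomorphic on $\overline{B_i}$. By the maximum principle it is bounded by $C(1+R^2\epsilon)$ on all of $\{|w|\le R\}$, where it is holomorphic. Cauchy's estimate now shows that for $w,w'\in E_k$ with $|w|,|w'|\le L\le R/2$,
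\[
|G_k(w)-G_k(w')|\le CL(1+R^2\epsilon)/R+CR^2\epsilon.
\]
Average over $w'\in\partial B_1$, let $D\to\infty$, and then let $R\to\infty$. We obtain
\begin{equation}\label{eq:liouville}
G_k(w)-F_k\to0\quad\text{uniformly on bounded parts of }E_k.
\end{equation}
Taking $w=z_k$ gives $F_{k-1}-F_k\to0$. Therefore $\liminf|F_{k_0}|\ge\frac12$.

Suppose that $k_0<N$. Any fixed $w$ with $|w|\ge1$ eventually lies in $E_{k_0}$, and \eqref{eq:Gbound} and \eqref{eq:liouville} give $\limsup|F_{k_0}|\le C|w|^{-d_{k_0}}$. This is a contradiction when $|w|$ is large.

Suppose instead that $k_0=N$. The fixed vector $u_N$ has weight at least $N$, so it is a finite sum of vectors $x_{(-2)}y$ with $x,y$ homogeneous and $\wt x+\wt y=\wt u_N-1$. Write each of these as the integral of $w^{-2}x(w)y(0)$ over $\partial B_1$. The resulting configurations have total weight at most $D-1$, so \eqref{eq:resolve} gives $|F_N|\le C\epsilon$. This is again a contradiction.
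\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:ratio} we have $M_D\le K^D$ for some $K$. Then \eqref{eq:resolve} gives \eqref{eq:stable} with $K(a)=K^{\wt a}C(a)$. The correlation functions of a graded subalgebra, or of a quotient by a proper graded ideal, are among those of the original algebra. Hence stability passes to subquotients.
\end{proof}

\section{Exponentiating the stress tensor without unitarity}\label{sec:banach}

From now until the end of Section~\ref{sec:duality}, $\cV$ is a stable self-dual VOA.

\subsection{A norm defined by correlation functions}

\begin{lem}\label{lem:disk}
There is a norm $|\cdot|$ on $\cV$ such that $|\ip{g_1,a_1;\dots;g_n,a_n}|\le\prod|a_i|$ whenever the $g_i:\bbD\to\bbP^1$ are univalent with disjoint images.
\end{lem}
\begin{proof}
Choose a homogeneous basis $\{e\}$ of $\cV$, with dual functionals $e^*$, and take the constants $K(e)$ positive. Set
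\[
|a|=\sup_\rho\sum_e4^{\wt e}K(e)\,|e^*(\rho_*a)|,
\]
where $\rho$ runs over the univalent maps $\bbD\to\bbC$ with $\rho(0)=0$ and $\rho'(0)=1$. This class is compact, so the supremum is finite.

Shrinking the disks slightly and applying a fractional linear map, we may assume that no $g_i$ takes the value $\infty$. Then $(g_i-g_i(0))_*=g_i'(0)^{L_0}\rho_{i*}$ with $\rho_i$ as above. Koebe's theorem gives $r_i\ge|g_i'(0)|/4$ for the points $z_i=g_i(0)$. The claim follows from \eqref{eq:stable}.
\end{proof}

A \textbf{test configuration} is a list $\lambda=(h;\bg)$, where $h,g_1,\dots,g_n$ are univalent on $\bbD$ with disjoint images, $n\ge0$, and $|a_i|\le1$. It defines a functional $\lambda(v)=\ip{h,v;\bg}$. Let $\Lambda$ be the set of test configurations, and put
\[
p(v)=\sup_{\lambda\in\Lambda}|\lambda(v)|\le|v|,\qquad p^*(u)=\sup_{p(v)\le1}|(u,v)|.
\]
Since the two-point functions are nondegenerate, $p$ is a norm. Both $p$ and $p^*$ are invariant under rotations. In the involutive case we replace $|a|$ by $\max(|a|,|\theta a|)$. Complex conjugation of configurations then shows that $p$ and $p^*$ are $\theta$-invariant.

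Let $\cB\subset\ell^\infty(\Lambda)$ be the completion of $\cV$ for $p$. The $P_n$ are averages of rotations, so they are contractive, and the Fej\'er means of $\sum P_n\xi$ converge to $\xi$. It follows that $\cB\subset\widehat\cV$, and that $p$ is the dual norm of $p^*$. The space $\cB^\infty$ of smooth vectors consists of those $\xi$ for which $p(P_n\xi)$ decreases rapidly.

By a \textbf{matrix} we mean a linear map $x:\cV\to\widehat\cV$, or equivalently a bilinear form on $\cV$. We use the following terms.
\begin{itemize}
\item $x$ is \textbf{$p$-bounded} by $C$ if $|(u,xv)|\le Cp^*(u)p(v)$ for $u,v\in\cV$.
\item $x$ is \textbf{bibounded} if $x$ and $x^\top$ are both $p$-bounded. The larger of the two optimal constants is denoted $\tn x$.
\item A family of matrices is \textbf{regular} if for each $k$ there are $C$ and $l$ such that $\tn{P_mxP_n}\le C(1+m)^{-k}(1+n)^l$ for all members $x$ and all $m,n$.
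\end{itemize}
Bounds of these kinds survive entrywise limits. A regular family acts equicontinuously on $\cB^\infty$, and products of regular families are regular. A regular bibounded matrix extends to a bounded operator on the completions for both $p$ and $p^*$. Thus $\tn{xy}\le\tn x\,\tn y$ for two such matrices.

\begin{lem}\label{lem:basic}
Let $\psi:\bbD\to\bbD$ be univalent with $\psi(0)=0$, and let $a\in\cV(d)$.
\begin{enumerate}[(i)]
\item $\psi_*$ is $p$-bounded by $1$.
\item If the disk $B(z,\delta)$ lies in $\bbD\setminus\psi(\bbD)$, then $Y(a,z)\psi_*$ is $p$-bounded by $\delta^{-d}|a|$.
\item If $a$ is quasiprimary, then $\tn{P_mY(a,1)P_n}\le C_a(1+m+n)^d$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), replace $h$ by $h\circ\psi$ in a test configuration.

The left side of \eqref{eq:ope} is bounded uniformly in $\lambda\in\Lambda$, locally in $z$, as one sees by choosing small disjoint disks about $0$ and $z$. Hence the Laurent series $Y(a,z)v$ converges in $\cB$ for $0<|z|<1$. Now (ii) follows from
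\[
\lambda(Y(a,z)\psi_*v)=\ip{h\circ\psi,v;\ h(z+\delta\,\cdot\,),\delta^{-d}a;\ \bg}.
\]

For (iii), apply (ii) with $2\delta=(m+n+2)^{-1}$, $z=1-\delta$ and $\psi(\zeta)=(1-2\delta)\zeta$. The same bound holds for the transpose because $a_n^\top=\pm a_{-n}$.
\end{proof}

In particular, the fields $Y[\ba]$ form a regular family when $\ba$ ranges over a bounded subset of $C^\infty(S^1,\cV_{\le d})$.

\subsection{Quasiconformal deformation of test configurations}

A \textbf{deformation} is a smooth orientation-preserving embedding $\Psi:\overline\bbD\to\bbC$ which is the identity on $|z|\le\frac14$ and is holomorphic near $S^1$. Let $\lambda=(h;\bg)\in\Lambda$. Push the Beltrami coefficient of $\Psi$ forward by $h$, extend it by zero to $\bbP^1$, and let $F$ be a quasiconformal solution of the resulting Beltrami equation. Then $h^\Psi=F\circ h\circ\Psi^{-1}$ is univalent on $\Psi(\bbD)$, and its image is disjoint from those of the univalent maps $F\circ g_i$. We put
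\[
\lambda^\Psi(v)=\ip{h^\Psi,v;\ F\circ g_1,a_1;\dots;F\circ g_n,a_n}.
\]
This does not depend on the normalization of $F$. If $\Psi(\bbD)\supset s\bbD$, then $\lambda^\Psi\circ s^{L_0}$ is given by a test configuration.

Fix a smooth function $\chi$ on $\bbC$ which is $0$ for $|z|\le\frac14$ and $1$ for $|z|\ge\frac12$. For a trigonometric polynomial $f$, we regard $X(z)=zf(z)$ as a holomorphic vector field on $\bbC^\times$.

\begin{lem}\label{lem:ward}
Let $\Psi_t$ be a smooth family of deformations, holomorphic on $|z|>\frac23$, with $\Psi_0=\mathrm{id}$ and $\partial_t\Psi_t|_{t=0}=\chi X$. Then
\[
\partial_t\lambda^{\Psi_t}(v)\big|_{t=0}=-\lambda(T(f)v)+\kappa\,\lambda(v),\qquad\kappa=\frac c{12}\cdot\frac1{2\pi i}\oint_{|z|=3/4}X\,Sh\,dz.
\]
We have $|\kappa|\le C_0\|f\|_{C^4}$, where $C_0$ depends only on $c$.
\end{lem}
\begin{proof}
Choose the coordinate on $\bbP^1$ so that all centres are finite and $h$ has no pole in $|z|\le\frac78$. Normalize the solutions $F_t$ to fix $0,1,\infty$. By \cite{AB60}, $F_t=\mathrm{id}+tZ+o(t)$ locally uniformly, and $Z$ is a holomorphic vector field on the complement of $h(\{|z|\le\frac23\})$ in $\bbP^1$.

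The maps $h_t=h^{\Psi_t}$ are differentiable in $t$ near the circle $|z|=\frac34$, and hence inside it by Cauchy's formula. Write $\dot h=h'\alpha$. Differentiating $F_t\circ h=h_t\circ\Psi_t$ gives $h^*Z=\alpha+X$ near that circle. The derivative we wish to compute is $\lambda(L(\alpha)v)+\sum_i\lambda_i(v)$, where $\lambda_i$ is obtained from $\lambda$ by applying $L(g_i^*Z)$ to $a_i$.

Let $Q(w)$ be the correlation function $\lambda(v)$ with an additional insertion $\nu(w)$. It is rational and is $O(w^{-4})$ at infinity. By \eqref{eq:huang} and \eqref{eq:ope},
\[
Q(h(z))h'(z)^2=\sum_nz^{-n-2}\lambda(L_nv)-\tfrac c{12}Sh(z)\lambda(v).
\]
The same formula in the coordinate $g_i$ shows that the residue of $QZ\,dw$ at $g_i(0)$ is $\lambda_i(v)$. The residue theorem, applied outside the curve $h(\{|z|=\frac34\})$, therefore gives
\[
\lambda(L(\alpha)v)+\lambda(T(f)v)-\kappa\lambda(v)+\sum_i\lambda_i(v)=0.
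\]
This is the asserted formula.

Finally, the Kraus-Nehari inequality $|Sh(z)|\le6(1-|z|^2)^{-2}$ holds for every univalent $h$ \cite{Dur83}. So the coefficient of $z^{n-2}$ in $Sh$ is $O(n^2)$, uniformly in $h$, and $|\kappa|\le C\sum n^2|\hat f(-n)|\le C_0\|f\|_{C^4}$.
\end{proof}

\begin{cor}\label{cor:linear}
For each $j$ we have $\tn{L_jP_n}\le C_j(1+n)$. For each trigonometric polynomial $f$ there is $t_0>0$ such that the series $e^{-tT(f)}v$ converges absolutely in $\cB^\infty$ for all $v\in\cV$ and $|t|<t_0$.
\end{cor}
\begin{proof}
Take $f=z^j$ and $\Psi_t=\mathrm{id}+t\chi X$, with $t$ small and complex. The Beltrami coefficient is holomorphic in $t$, and hence so is $\lambda^{\Psi_t}(v)$ \cite{AB60}. Since $\Psi_t(\bbD)\supset(1-C|t|)\bbD$, we have $|\lambda^{\Psi_t}(v)|\le(1-C|t|)^{-n}p(v)$ for $v\in\cV(n)$. Apply Cauchy's estimate on a circle of radius comparable to $(1+n)^{-1}$. Lemma~\ref{lem:ward} then gives $p(L_jv)\le C_j(1+n)p(v)$. The transpose is handled by $L_j^\top=L_{-j}$.

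If $f$ has degree at most $m\ge1$ and $v\in\cV(n)$, then $T(f)^kv\in\cV_{\le n+km}$, and the sum of the norms of its components is at most $C^kp(v)\prod_{i<k}(1+n+im)$. So we may take $t_0=(Cm)^{-1}$.
\end{proof}

We now integrate Lemma~\ref{lem:ward} for two types of trigonometric polynomials:
\begin{enumerate}[(I)]
\item $f=-ib$, where $b$ is real on $S^1$;
\item $f(z)=q(1/z)$, where $q$ is a polynomial with $\Re q\ge0$ on $\bbD$.
\end{enumerate}
Let $\Phi_t$, $t\ge0$, be the flow of $\chi X$. In case (I) it preserves $\overline\bbD$. In case (II) it is defined on all of $\bbC$, and maps $\{|z|\ge1\}$ holomorphically into itself. In both cases $\Phi_t$ restricts to a deformation with $\Phi_t(\bbD)\supset\bbD$.

\begin{prop}\label{prop:flow}
If $f$ is of type \textup{(I)} or \textup{(II)}, then $e^{-tT(f)}$ extends to a strongly continuous semigroup $W_t$ on $\cB$. For every $\lambda\in\Lambda$ and $t\ge0$ there is $k\in\bbC$ with
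\[
\lambda\circ W_t=e^{-k}\lambda^{\Phi_t},\qquad|k|\le C_0t\|f\|_{C^4}.
\]
In particular $\|W_t\|\le\exp(C_0t\|f\|_{C^4})$.
\end{prop}
\begin{proof}
Put $\lambda_t=\lambda^{\Phi_t}\in\Lambda$. Because $\Phi_s$ is holomorphic on $\Phi_t(\bbD)\setminus\bbD$, composing the quasiconformal maps gives $\lambda_{t+s}=(\lambda_t)^{\Phi_s}$. By Lemma~\ref{lem:ward}, the right derivative of $\lambda_t(v)$ is $-\lambda_t(T(f)v)+\kappa_t\lambda_t(v)$. All terms here are continuous in $t$ \cite{AB60}. Hence $\mu_t=\exp(-\int_0^t\kappa_s\,ds)\lambda_t$ satisfies
\[
\dot\mu_t(v)=-\mu_t(T(f)v),\qquad|\mu_t(v)|\le\exp(C_0t\|f\|_{C^4})\,p(v),\qquad v\in\cV.
\]
By Taylor's formula and Corollary~\ref{cor:linear}, $\mu_{t+s}(v)=\mu_t(e^{-sT(f)}v)$ for $0\le s<t_0$.

Taking $t=0$ and the supremum over $\lambda$, we see that $e^{-sT(f)}$ extends to a bounded operator $W_s$ with the stated norm. The semigroup law for small times follows by multiplying the series, and it defines $W_t$ for all $t$. Iterating $\mu_{t+s}=\mu_t\circ W_s$ gives $\mu_t=\lambda\circ W_t$.
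\end{proof}

\subsection{Real vector fields}

If $b\in C^\infty(S^1)$ is real, then $\dot\ba_t=D_{ib}\ba_t$ is a linear transport equation on the circle with values in $\cV_{\le d}$. Its solution $\ba_t$, with $\ba_0=\ba$, depends continuously on $(t,b,\ba)$ in the $C^\infty$ topology. The support of $\ba_t$ moves with the flow of the vector field $b\,\partial_\vartheta$, where $z=e^{i\vartheta}$.

\begin{prop}\label{prop:diff}
For real $b\in C^\infty(S^1)$ there is a one-parameter group of matrices $U_b(t)$, regular and uniformly bibounded for bounded $t$, such that $U_b(t)^\top=U_{\check b}(t)$ and, on $\cB^\infty$,
\begin{equation}\label{eq:cov}
\tfrac d{dt}U_b(t)=iT(b)U_b(t),\qquad U_b(t)Y[\ba]=Y[\ba_t]U_b(t).
\end{equation}
\end{prop}
\begin{proof}
Suppose first that $b$ is a trigonometric polynomial. Proposition~\ref{prop:flow}, applied to $\pm b$ and $\pm\check b$, gives a group $U_b(t)$ on $\cB$. For small $t$ the power series shows that $U_b(t)^\top=U_{\check b}(t)$, so that
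\begin{equation}\label{eq:Ubound}
\tn{U_b(t)}\le\exp(C_0|t|\,\|b\|_{C^4}).
\end{equation}
For $\xi\in\cB^\infty$ the orbit $U_b(s)\xi$ has derivative $U_b(s)iT(b)\xi$ in $\cB$, as one sees by approximating $\xi$ from $\cV$.

If $v\in\cV$ and $s$ is small, then $U_b(s)v$ is differentiable in $\cB^\infty$. By \eqref{eq:comm}, the function $s\mapsto U_b(t-s)Y[\ba_s]^kU_b(s)v$ has zero derivative. Thus $Y[\ba_t]^kU_b(t)v=U_b(t)Y[\ba]^kv$ for small $t$. Choose $\ba$ so that $\ba_t=z\nu$. Since $Y[z\nu]=L_0$, this gives
\begin{equation}\label{eq:reg}
L_0^kU_b(t)=U_b(t)Y[\ba]^k.
\end{equation}
Hence $U_b(t)$ is regular for small $t$. By taking products, it is regular and satisfies \eqref{eq:cov}, \eqref{eq:Ubound}, \eqref{eq:reg} and the transpose formula for all $t$.

By \eqref{eq:Ubound} and \eqref{eq:reg}, the $U_b(t)$ form a regular family when $t$ is bounded and $b$ is bounded in $C^\infty(S^1)$. For smooth $b$, choose real trigonometric polynomials $b_j\to b$. The identity
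\[
U_{b_j}(t)-U_{b_l}(t)=\int_0^tU_{b_j}(t-s)\,iT(b_j-b_l)\,U_{b_l}(s)\,ds
\]
shows that $U_{b_j}(t)$ converges pointwise on $\cB^\infty$, locally uniformly in $t$. All of the assertions pass to the limit.
\end{proof}

When $b$ has degree at most one, $U_b(t)$ fixes $\Omega$ and acts on the test functions of $\varphi_a$ by $\beta_d$. These groups therefore generate the Wightman representation $U$ of $\Mob$ on $\cD$, and extend it to a strongly continuous representation on $\cB$. The matrices $U(\gamma)$ are regular and bibounded, locally uniformly in $\gamma$. Transposition maps $U(\Mob)$ to itself by a smooth anti-automorphism of $\Mob$, and $V_t^\top=V_{-t}$.

\section{Bounded localized vertex operators}\label{sec:local}

Let $q$ be smooth on $\overline\bbD$ and holomorphic in $\bbD$, with $\Re q\ge0$. The flow $\psi_t$ of $-zq(z)\partial_z$ satisfies
\begin{equation}\label{eq:inward}
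\partial_t\log|\psi_t(z)|=-\Re q(\psi_t(z)).
\end{equation}
So for $t\ge0$ it is a smooth embedding of $\overline\bbD$ into itself, holomorphic in $\bbD$. Put $R_t=(\psi_t)_*$, which equals $e^{-tT(q)}$ on each $\cV_{\le n}$.

\begin{lem}\label{lem:annulus}
The matrices $R_t$ are regular and uniformly bibounded for bounded $t\ge0$. If $z\in\bbD\setminus\psi_t(\overline\bbD)$, then $Y(a,z)R_t$ is bibounded, locally uniformly in $z$ and uniformly for $a$ in bounded subsets of $\cV_{\le d}$.
\end{lem}
\begin{proof}
Lemma~\ref{lem:basic} gives the required $p$-bounds for $R_t$ and $Y(a,z)R_t$, so we must bound the transposes. Regularity of $R_t$ will then follow because it does not raise weights. Since $Y(L_{-1}a,z)=\partial_zY(a,z)$, Cauchy's estimate allows us to assume that $a\in\cV(d)$ is quasiprimary.

Suppose first that $q$ is a polynomial, and apply Proposition~\ref{prop:flow} to $f(z)=q(1/z)$. The power series and the semigroup law show that $W_t=R_t^\top$, which bounds $R_t^\top$. We also have the identity of matrices
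\[
(Y(a,z)R_t)^\top=(-1)^dz^{-2d}\,W_tY(a,1/z).
\]
For $|z|\ge1$ we have $\Phi_t(z)=1/\psi_t(1/z)$. Hence the domain $O=\Phi_t(\bbD)$ is the complement in $\bbP^1$ of the image of $\psi_t(\overline\bbD)$ under inversion.

Let $\lambda\in\Lambda$ and write $\lambda^{\Phi_t}=(h_t;\bg_t)$. By Proposition~\ref{prop:flow} and \eqref{eq:ope},
\begin{equation}\label{eq:continue}
\lambda(W_tY(a,\zeta)v)=e^{-k}\ip{h_t,v;\ h_t(\zeta+\,\cdot\,),a;\ \bg_t},\qquad0<|\zeta|<1.
\end{equation}
The map $h_t$ is univalent on $O$, with image disjoint from the disks of $\bg_t$. So the right side of \eqref{eq:continue} is holomorphic on $O\setminus\{0\}$, and locally bounded there uniformly in $\lambda$. It defines a holomorphic continuation of $\zeta\mapsto W_tY(a,\zeta)v$ with values in $\ell^\infty(\Lambda)$. By the identity theorem, this continuation takes values in the closed subspace $\cB$, and its pairing with $u\in\cV$ is the Laurent polynomial $(R_tu,Y(a,\zeta)v)$.

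If $B(z,\delta)\subset\bbD\setminus\psi_t(\overline\bbD)$, then $B(1/z,\delta)\subset O\setminus\bbD$. At $\zeta=1/z$ the right side of \eqref{eq:continue} is therefore at most
\[
\exp(C_0t\|q\|_{C^4})\,\delta^{-d}|a|\,p(v).
\]
This bounds the transpose, with a constant which does not involve the degree of $q$.

For general $q$, use its Fej\'er means. They have non-negative real part and converge to $q$ in $C^\infty$, so their flows converge uniformly on $\overline\bbD$. The bounds above hold uniformly along this sequence, with $\delta/2$ in place of $\delta$, and the matrices converge entrywise.
\end{proof}

\begin{thm}\label{thm:local}
Let $a$ be quasiprimary and let $\supp f\subset I$. There is a regular family of matrices $x_t$, defined for small $t>0$, such that:
\begin{enumerate}[(i)]
\item each $x_t$ is bibounded;
\item $x_t$ commutes with $Y[\ba]$ whenever $\supp\ba\subset I'$;
\item $x_t\to\varphi_a(f)$ entrywise as $t\to0$.
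\end{enumerate}
\end{thm}
\begin{proof}
Choose a smooth function $b\ge0$ which is supported in $I$ and is positive on $\supp f$. Let $q$ be holomorphic in $\bbD$ with boundary values $b+i\tilde b$, where $\tilde b$ is real. Put
\[
x_t=U_{\tilde b}(t)\,R_t\,\varphi_a(f)\,R_t\,U_{\tilde b}(t).
\]
This family is regular. Its four outer factors tend entrywise to the identity, which gives (iii).

For (i) it is enough to treat $R_t\varphi_a(f)R_t$. Let $d=\wt a$. By \eqref{eq:huang}, and since $\psi_t$ is smooth up to the boundary, we have entrywise
\[
R_t\varphi_a(f)R_t=\frac1{2\pi i}\oint f(z)z^{d-1}\,Y\big(((\psi_t)_z)_*a,\psi_t(z)\big)R_{2t}\,dz.
\]
Let $z\in\supp f$. Since $b(z)>0$, equation \eqref{eq:inward} shows that $\psi_t(z)\in\bbD$. It also shows that $z\notin\psi_t(\overline\bbD)$, because a trajectory ending on $S^1$ must stay in $S^1\cap\{b=0\}$. By injectivity, $\psi_t(z)\notin\psi_{2t}(\overline\bbD)$. Lemma~\ref{lem:annulus} and the compactness of $\supp f$ now give (i).

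For (ii), let $\supp\ba\subset I'$ and let $\ba_s$ solve the transport equation for $\tilde b$. For $|s|$ below a bound independent of $\ba$, the support of $\ba_s$ misses $\supp b$, and so $D_q\ba_s=D_{i\tilde b}\ba_s$. The operators $R_s$ are differentiable on $\cB^\infty$ with derivative $-T(q)R_s$. By \eqref{eq:comm}, both $R_{t-s}Y[\ba_{-s}]R_s$ and $R_{t-s}Y[\ba_{t-s}]R_s$ are constant in $s$. Thus
\[
R_tY[\ba]=Y[\ba_{-t}]R_t,\qquad R_tY[\ba_t]=Y[\ba]R_t.
\]
Together with \eqref{eq:cov}, this shows that $Y[\ba]$ commutes with $U_{\tilde b}(t)R_t$ and with $R_tU_{\tilde b}(t)$. It commutes with $\varphi_a(f)$ by locality.
\end{proof}

\section{Hilbert and Krein space completions}\label{sec:hilbert}

Call a regular bibounded matrix $y$ \textbf{smooth} if $\gamma\mapsto U(\gamma)yU(\gamma)^{-1}$ is smooth for the norm $\tn\cdot$. Write $\ad^\alpha y$ for its iterated derivatives at the identity along a fixed basis of the Lie algebra, and put
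\[
\tn y_2^2=\sum_{|\alpha|\le2}\tn{\ad^\alpha y}^2.
\]
Smoothness under rotations gives $\tn{P_myP_n}=O((1+|m-n|)^{-k})$ for all $k$. It follows that $y^\top$ is regular as well, and hence smooth.

We will use two kinds of smooth matrices. The first are the blocks $P_myP_n$ of an arbitrary matrix, for which Corollary~\ref{cor:linear} gives
\begin{equation}\label{eq:block}
\tn{P_myP_n}_2\le C(1+m+n)^2\,\tn{P_myP_n}.
\end{equation}
The second are the averages
\[
x^\omega=\int\omega(\gamma)\,U(\gamma)xU(\gamma)^{-1}d\gamma,\qquad\omega\in C_c^\infty(\Mob),
\]
of a regular bibounded matrix $x$.

\begin{lem}\label{lem:hilbert}
Let $\mathfrak S$ be a countable set of smooth matrices with $\sum_{y\in\mathfrak S}\tn y_2^2<\infty$. Then $\cV$ has a Hilbert norm, with orthogonal weight spaces, which is its own dual norm with respect to $(\,\cdot\,,\,\cdot\,)$, and for which $\mathfrak S$ is uniformly bounded and $U$ is locally uniformly bounded. In the involutive case $\theta$ can be made isometric.
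\end{lem}
\begin{proof}
Enlarge $\mathfrak S$ by small non-zero multiples of the matrices $v\mapsto(u,v)\Omega$, with $u$ in a basis of $\cV$. Then close it under transposition and, in the involutive case, under conjugation by $\theta$. The sum remains finite.

Put $w(\gamma)=(1-|\gamma(0)|^2)^L$. The Cartan decomposition and the exponential bound on $V_t$ show that $A=\int\|U(\gamma)\|^2w(\gamma)\,d\gamma$ is finite for large $L$. The ratio $w(\gamma\gamma')/w(\gamma)$ is bounded uniformly in $\gamma$ and locally uniformly in $\gamma'$, and it equals $1$ if $\gamma'$ is a rotation.

Let $(y_j)$ list the operators $\ad^\alpha y$ with $y\in\mathfrak S$ and $|\alpha|\le2$, all multiplied by one positive constant chosen so that $A\sum\|y_j\|^2\le\frac12$. Define Hilbert seminorms on $\cB$ by
\[
\sigma_0(\xi)=|(\Omega,\xi)|,\qquad\sigma_{k+1}(\xi)^2=\sum_j\int\sigma_k(y_jU(\gamma)\xi)^2\,w(\gamma)\,d\gamma,\qquad\sigma^2=\sum_{k\ge0}\sigma_k^2.
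\]
Then $\sigma_k^2\le C2^{-k}p^2$, so $\sigma$ is finite and continuous. It satisfies
\begin{equation}\label{eq:sigma}
\sigma(\xi)^2=|(\Omega,\xi)|^2+\sum_j\int\sigma(y_jU(\gamma)\xi)^2\,w(\gamma)\,d\gamma.
\end{equation}
Since $\Mob$ is unimodular, a change of variable shows that $U$ is locally uniformly bounded for $\sigma$, and that rotations are isometric.

Let $y\in\mathfrak S$. We apply the Sobolev embedding $H^2\subset C^0$, on a relatively compact neighbourhood $\mathcal N$ of the identity in the three-dimensional group $\Mob$, to the function $\gamma\mapsto U(\gamma)^{-1}yU(\gamma)\xi$. Together with \eqref{eq:sigma} this gives
\[
\sigma(y\xi)^2\le C\sum_{|\alpha|\le2}\int_{\mathcal N}\sigma\big(U(\gamma)^{-1}(\ad^\alpha y)U(\gamma)\xi\big)^2d\gamma\le C'\sigma(\xi)^2,
\]
with $C'$ independent of $y$. In particular every functional $(u,\,\cdot\,)$ with $u\in\cV$ is $\sigma$-bounded, so $\sigma$ is a norm on $\cV$. In the involutive case we replace $\sigma^2$ by $\sigma^2+\sigma(\theta\,\cdot\,)^2$, which has the same properties.

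Let $\sigma^*$ be the dual norm on $\cV$. The weight spaces are orthogonal for both norms. On each $\cV_{\le n}$ take the complex interpolation norm $[\sigma,\sigma^*]_{1/2}$, which is the geometric mean of the two inner products. These norms are compatible as $n$ varies. The resulting Hilbert norm on $\cV$ is its own dual, because interpolation commutes with duality and is symmetric at the midpoint \cite{BL76}. It is $\theta$-invariant when $\sigma$ is.

If $y$ and $y^\top$ are $\sigma$-bounded by $C$, then the compressions of $y$ to the spaces $\cV_{\le n}$ are bounded by $C$ for both $\sigma$ and $\sigma^*$, and hence for the new norm. This applies to the elements of $\mathfrak S$ and to the $U(\gamma)$.
\end{proof}

We now choose $\mathfrak S$. Let $a$ run through a basis of quasiprimary vectors, $J$ through the intervals with rational endpoints, $f$ through a countable dense subset of $C_c^\infty(J)$, and $\omega$ through a sequence of test functions shrinking to the delta function at the identity. Let $x_t$ be given by Theorem~\ref{thm:local} for $(a,f,J)$.

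The averages $x_t^\omega$ form a regular family, and converge entrywise to $\varphi_a(f^\omega)$, where $f^\omega=\int\omega(\gamma)\beta_d(\gamma)f\,d\gamma$. By \eqref{eq:block} and dominated convergence, there are an exponent $k$ and a sequence $t_j\to0$ for which the matrices
\begin{equation}\label{eq:family}
(1+m+n)^{-k}P_m\big(x_{t_j}^\omega-\varphi_a(f^\omega)\big)P_n,\qquad j,m,n\ge0,
\end{equation}
are square-summable for $\tn\cdot_2$. For large $k$ the same is true of the matrices $(1+m+n)^{-k}P_mY(a,1)P_n$. We also take each $x_{t_j}^\omega$, and each of its iterated commutators with $L_0$, as a family with one member. Altogether we have countably many square-summable families. We multiply each by a sufficiently small positive constant and let $\mathfrak S$ be their union.

Let $\cH$ be the completion of $\cV$ for the norm of Lemma~\ref{lem:hilbert}. Each of the families just listed is uniformly bounded on $\cH$.

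\begin{prop}\label{prop:H}
Part \textup{(i)} of Theorem~\ref{thm:B} holds. The smeared fields and the $U(\gamma)$ preserve $\cH^\infty$, and $\cP(I)\Omega$ is dense in $\cH$ for each interval $I$.
\end{prop}
\begin{proof}
The bounds on the blocks of $Y(a,1)$ are polynomial energy bounds, so the fields act continuously on $\cH^\infty$. Products of bounded operators on $\cH$ are computed by matrix multiplication, and therefore $U$ is a representation on $\cH$. It is locally bounded and has continuous matrix entries. So it is weakly continuous, and hence strongly continuous. Equation \eqref{eq:reg} shows that it preserves $\cH^\infty$, and the covariance relations hold there by continuity. Finally, $\cD$ embeds continuously and densely in $\cH$, so the last claim follows from Theorem~\ref{thm:quoted}.
\end{proof}

\section{The Bisognano-Wichmann property and Haag duality}\label{sec:duality}

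Define $\cA(I)$ by \eqref{eq:net}. It is a weakly closed subspace containing $1$, and it is isotonous and M\"obius covariant. Since $\cH$ is self-dual, every $x\in B(\cH)$ has a bounded transpose.

Write $J\Subset I$ if the closure of the interval $J$ lies in $I$. Let $\cA_\infty(I)$ consist of the operators which belong to $\cA(J)$ for some $J\Subset I$, and which are norm-smooth under conjugation by rotations. Such an operator and its transpose act continuously on $\cH^\infty$, and the operator commutes there with $\cP(I')$. Thus $\cA_\infty(I)$ is an algebra, and $\cA_\infty(I)\cA(I)\subset\cA(I)$.

\begin{lem}\label{lem:approx}
\begin{enumerate}[(i)]
\item Every element of $\cA(I)$ is the strong limit of a bounded sequence in $\cA_\infty(I)$. In particular $\cA(I)$ is an algebra.
\item If $\supp f\subset I$, then $\varphi_a(f)$ lies in the closure of $\cA_\infty(I)$ for the pointwise convergence of bilinear forms on $\cH^\infty$.
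\item The vector $\Omega$ is cyclic for $\cA(I)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), conjugate by elements $\gamma_n\to1$ of $\Mob$ with $\gamma_nI\Subset I$, and then average over sufficiently small rotations.

For (ii), it suffices by continuity to take $a$, $J\Subset I$ and $f$ from the countable sets chosen in Section~\ref{sec:hilbert}. When $\omega$ has small support, Theorem~\ref{thm:local}(ii) and the choice of $\mathfrak S$ give $x_{t_j}^\omega\in\cA_\infty(I)$. The family \eqref{eq:family} is uniformly bounded on $\cH$, and $x_{t_j}^\omega\to\varphi_a(f^\omega)$ entrywise. So this convergence holds for the forms on $\cH^\infty$. Finally $f^\omega\to f$ as $\omega$ shrinks.

For (iii), suppose that $(\eta,\cA(I)\Omega)=0$, and fix $J\Subset I$. A smooth average $\eta'$ of small rotations of $\eta$ lies in $\cH^\infty$ and annihilates $\cA(J)\Omega$. We claim that $(\eta',x\varphi_1\cdots\varphi_k\Omega)=0$ for all $x\in\cA_\infty(J)$ and all fields $\varphi_i$ smeared in $J$. This follows by induction on $k$, on approximating $\varphi_1$ as in (ii) between the smooth vectors $x^\top\eta'$ and $\varphi_2\cdots\varphi_k\Omega$. Hence $\eta'$ annihilates $\cP(J)\Omega$, so $\eta'=0$. Shrinking the average gives $\eta=0$.
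\end{proof}

The group $V_t$ need not be unitary or even uniformly bounded, but it grows at most exponentially. For $\epsilon>0$ we may therefore define commuting bounded operators, entire in $\tau$, by
\[
E_\epsilon(\tau)=\frac1{\sqrt{\pi\epsilon}}\int_{-\infty}^\infty e^{-(t-\tau)^2/\epsilon}\,V_t\,dt.
\]
They satisfy $E_\epsilon(\tau+t)=V_tE_\epsilon(\tau)$ for real $t$ and $E_\epsilon(\tau)^\top=E_\epsilon(-\tau)$, and $E_\epsilon(0)\to1$ strongly as $\epsilon\to0$.

\begin{lem}\label{lem:BW}
Suppose that $x\in\cA(I_\pm)$, or that $x=P_1x_0P_2$ with $x_0\in\cA_\infty(I_\pm)$ and $P_1,P_2\in\cP(I_\pm)$. Then
\[
E_\epsilon(\pm i\pi)\,x\Omega=E_\epsilon(0)\,x^\top\Omega.
\]
\end{lem}
\begin{proof}
We treat the upper signs. Let $Q\in\cP(I_-)$. For $\eta\in\cH$, let $G_\eta$ be the continuation of $(\eta,V_tQ\Omega)$ to the strip $-\pi\le\Im\tau\le0$ given by Theorem~\ref{thm:quoted}. It is determined by its values on the real line. So the map $\eta\mapsto G_\eta$ has closed graph, and is continuous for locally uniform convergence. Since $G_\eta(t+is)=G_{V_{-t}\eta}(is)$, the function $G_\eta$ grows at most exponentially. We may thus shift the contour in the Gaussian integral, and obtain
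\begin{equation}\label{eq:polyBW}
E_\epsilon(-i\pi)Q\Omega=E_\epsilon(0)Q^\top\Omega.
\end{equation}

For either kind of $x$ we have $(x^\top\Omega,Q\Omega)=(x\Omega,Q^\top\Omega)$. Replace $Q$ by $V_tQV_{-t}$, whose transpose is $V_tQ^\top V_{-t}$, and integrate against the Gaussian. By \eqref{eq:polyBW},
\[
(x^\top\Omega,E_\epsilon(0)Q\Omega)=(x\Omega,E_\epsilon(0)Q^\top\Omega)=(x\Omega,E_\epsilon(-i\pi)Q\Omega).
\]
Now transpose, and use the density of $\cP(I_-)\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Part (i) is Proposition~\ref{prop:H}.

\emph{The Bisognano-Wichmann property.} Let $x\in\cA(I_\pm)$, and consider the functions $e^{-\tau^2}E_\epsilon(\tau)x\Omega$ on the strip $0\le\pm\Im\tau\le\pi$. Each vanishes at infinity. By Lemma~\ref{lem:BW}, as $\epsilon\to0$ they converge uniformly on the two boundary lines, to $e^{-t^2}V_tx\Omega$ and $e^{-(t\pm i\pi)^2}V_tx^\top\Omega$ respectively. By the maximum principle they converge uniformly on the strip. This proves (iv).

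\emph{Locality.} Let $x_0\in\cA_\infty(I_+)$, $y\in\cA_\infty(I_-)$ and $P_1,P_2\in\cP(I_+)$, and put $x=P_1x_0P_2$. Applying Lemma~\ref{lem:BW} to $x$ and to $y$ gives
\begin{align*}
(E_\epsilon(0)x^\top\Omega,E_\epsilon(0)y\Omega)&=(E_\epsilon(i\pi)x\Omega,E_\epsilon(0)y\Omega)\\
&=(E_\epsilon(0)x\Omega,E_\epsilon(-i\pi)y\Omega)=(E_\epsilon(0)x\Omega,E_\epsilon(0)y^\top\Omega).
\end{align*}
Letting $\epsilon\to0$ we find $(\Omega,xy\Omega)=(\Omega,yx\Omega)$. As $y$ commutes with $P_1$ and $P_2$, this says that
\[
(P_1^\top\Omega,[x_0,y]P_2\Omega)=0.
\]
The vectors $P_1^\top\Omega$ fill $\cP(I_-)\Omega$ and the vectors $P_2\Omega$ fill $\cP(I_+)\Omega$. Both spaces are dense, so $[x_0,y]=0$. By Lemma~\ref{lem:approx}(i) and covariance, $\cA(I')\subset\cA(I)'$ for every interval $I$.

\emph{Haag duality.} Let $y\in\cA(I)'$, and let $\varphi$ be a field smeared in $J\Subset I$. A smooth average $y'$ of conjugates of $y$ by small rotations commutes with $\cA(J)$, and both $y'$ and $y'^\top$ preserve $\cH^\infty$. For $\xi,\eta\in\cH^\infty$ and $x\in\cA_\infty(J)$ we have $(\eta,xy'\xi)=(y'^\top\eta,x\xi)$. By Lemma~\ref{lem:approx}(ii) this remains true with $\varphi$ in place of $x$, so that
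\[
(\varphi^\top\eta,y'\xi)=(\eta,y'\varphi\xi).
\]
Shrinking the average gives the same identity for $y$. Hence $y\in\cA(I')$, which proves (iii).

The vector $\Omega$ is separating for $\cA(I)$ because it is cyclic for $\cA(I')$. An operator commuting with all $\cA(I)$ commutes weakly with all fields, by (iii) and a partition of unity. In particular it commutes with $L_0$, so it multiplies $\Omega$ by a scalar, and it equals that scalar by cyclicity. With Lemma~\ref{lem:approx}, this completes the proof of (ii).

\emph{Recovering the vertex algebra.} Suppose that a bounded invertible operator $\Gamma$ intertwines the nets, the representations of $\Mob$, and the vacua of two such theories. It then identifies the weight spaces, the operators $L_{-1},L_0,L_1$, and the smooth vectors. The vector $\varphi_a(f)\Omega$ depends only on $a$, $f$ and $L_{-1}$. If $\supp f\subset I$ and $y\in\cA_\infty(I')$, then $\varphi_a(f)y\Omega=y\varphi_a(f)\Omega$. Hence
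\[
\Delta=\varphi_a(f)-\Gamma^{-1}\varphi_{\Gamma a}(f)\Gamma
\]
vanishes on the dense subspace $\cA_\infty(I')\Omega$. The energy bounds provide a transpose $\Delta^\top:\cH^\infty\to\cH$, whose range annihilates that subspace. So $\Delta=0$. By a partition of unity $\Gamma$ intertwines all quasiprimary fields, and so it restricts to an isomorphism of vertex algebras. This proves (v).

\emph{The involutive case.} The Hermitian form is represented on $\cH$ by a self-adjoint operator. This operator is isometric, because the norm is self-dual and $\theta$-invariant. So its square is $1$, and $\cH$ is a Krein space. The Krein adjoint is $x^*=\theta x^\top\theta$. Transposition and conjugation by $\theta$ both carry the fields smeared in an interval to those smeared in its complex conjugate, and so they act in the same way on the algebras $\cA(I)$. The remaining assertions follow from this and from (iii).
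\end{proof}

\begin{rem}
If $\cV$ is unitary, the self-adjoint operator in the last paragraph is positive and therefore equals $1$. In that case $\cH$ is the usual Hilbert space completion, and the $\cA(I)$ are von Neumann algebras.
\end{rem}

\section{Applications to non-unitary models}\label{sec:examples}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The first assertion combines Theorems~\ref{thm:A} and~\ref{thm:B}. The triplet algebras are simple and $C_2$-cofinite \cite{AM08}, and have no vectors of weight one, so they are self-dual.

Lattice VOAs are $C_2$-cofinite \cite{DLM00}, and contain Heisenberg vertex algebras of every rank as graded subalgebras. If $j$ is a normalized Heisenberg current, the vector $\frac12j_{(-1)}j+\mu L_{-1}j$ has weight two and generates a Virasoro vertex algebra of central charge $1-12\mu^2$. So every simple Virasoro VOA is a graded subquotient of a lattice VOA. The same holds for simple principal $W$-algebras at non-critical level, because the Miura map embeds the universal $W$-algebra in a Heisenberg vertex algebra \cite{Ara17}. All of these VOAs are stable by Theorem~\ref{thm:A}. They are self-dual because they are simple and have no vectors of weight one.
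\end{proof}

For real $c$ the simple Virasoro VOA is involutive. In particular the Yang-Lee model, with $c=-22/5$, has a Haag dual net of weakly closed $*$-algebras of bounded operators on a Krein space.

We close by showing that for affine vertex algebras stability is equivalent to integrability of the vacuum module.

\begin{prop}\label{prop:affine}
Let $\mathfrak g$ be a simple Lie algebra. The simple affine vertex algebra $L_k(\mathfrak g)$ is stable if and only if $k\in\bbZ_{\ge0}$.
\end{prop}
\begin{proof}
For $k\in\bbZ_{\ge0}$ the algebra is $C_2$-cofinite \cite{DLM00}, so Theorem~\ref{thm:A} applies. Conversely, assume stability. Let $e$ and $f$ be the currents of a standard $\mathfrak{sl}_2$-triple for the highest root. The function
\[
G=\ip{e(z_1)\cdots e(z_n)f(w_1)\cdots f(w_n)}
\]
is holomorphic for $z_i\in\overline\bbD$ and $w_i\in3+\overline\bbD$, since neither $e$ nor $f$ has a singular operator product with itself.

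Choose the $2n$ points independently and uniformly in their disks. For $s\le1$ the probability that a given nearest neighbour distance $r_i$ is less than $s$ is at most $ns^2$. So the mean of $\log(1/r_i)$ is at most $\frac12\log n+\frac12$. As $\log|G|$ is plurisubharmonic, \eqref{eq:stable} bounds $|G|$ at the centre of the polydisk by $C^nn^n$.

On the other hand, the value at the centre is the two-point function of $e_{(-1)}^n\Omega$ and $f_{(-1)}^n\Omega$, which is
\[
\pm3^{-2n}\,n!\,k(k-1)\cdots(k-n+1).
\]
If $k\notin\bbZ_{\ge0}$, its modulus is at least $C^{-n}(n!)^2$ for some $C$. This contradicts the previous bound for large $n$.
\end{proof}

\end{document}
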